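\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand\Real{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cD{\mathcal{D}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cB{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\score}{\operatorname{score}}
\newcommand{\innprod}[2]{\langle#1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{algorithm}[thm]{Method}

\begin{document}
\title{Convex minimization with subquadratic memory\\ and polynomially many oracle calls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Lipschitz convex function of $n$ variables can be minimized to accuracy $\varepsilon$ with $(n\log(1/\varepsilon))^{O(1)}$ oracle calls and $n^{11/6}\log^{O(1)}(n/\varepsilon)$ bits of memory. Thus the quadratic memory of cutting-plane methods is not necessary for polynomial oracle complexity, a question raised by Woodworth and Srebro. The method is randomized, uses only function values, and assumes no smoothness or other structure. It never stores its preconditioner. It keeps a short record from which any entry of the preconditioner can be recovered by calling the oracle again, at a cost that does not grow during the run.

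\medskip\noindent
\textbf{Keywords:} non-smooth convex optimization, oracle complexity, memory-constrained methods, subgradient method, cutting-plane method, preconditioning.
\end{abstract}

\section{Introduction}

Black-box methods for convex optimization are compared by the number of oracle calls they need to reach an accuracy $\varepsilon$ \cite{NY}. In dimension $n$, two families are known to be optimal, each in its own regime.
\begin{itemize}
\item {\it (Sub)gradient methods.} They keep a few vectors. For non-smooth problems their complexity is a power of $1/\varepsilon$, which is optimal when $n$ is large compared with the number of iterations.
\item {\it Cutting-plane methods.} Their complexity is polynomial in $n$ and $\log(1/\varepsilon)$, but they keep an $n\times n$ matrix or $n$ subgradients.
\end{itemize}
Ito \cite{Ito} gave a unified analysis of the first family for non-smooth, weakly smooth and strongly convex problems, with a prox-function fixed in advance. At high accuracy those rates are no longer optimal, because the geometry can be adapted to the level sets of the objective. The apparent price of this adaptation is quadratic memory.

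Woodworth and Srebro \cite{WS} asked whether this price has to be paid. They noted that even a modest improvement on the $O(\varepsilon^{-2})$ calls of the subgradient method might require $\Omega(n^2)$ bits. For deterministic methods that have only a separation oracle, subquadratic memory does force a power of $1/\varepsilon$ \cite{Bl}.

This paper shows that, for convex minimization, $n^{11/6}\log^{O(1)}(n/\varepsilon)$ bits suffice for a polynomial number of calls (Theorem~\ref{main}). The proof has three main ingredients.

The first is a way to find curvature. For a given subspace of dimension $k$, about $\sqrt k$ stored vectors describe a random location at which a regularization of the level-set norm has bounded curvature, and has curvature bounded below on average in $k/4$ directions.

The second deals with roughness. Curvature can be read from finite differences only where the function is very close to a quadratic. We show that either a low-rank change of metric makes it so, or the third differences of the function vary in many directions.

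The third turns this variation into information. It finds about $K$ points with robustly independent gradients and describes all of them by about $K^{3/4}$ stored vectors. Such points may be exponentially rare, and this is the main difficulty.

The exponent of our polynomial is large, and the result is not meant as a practical method. We do not reach nearly linear memory, which is what Question~2 of \cite{WS} asks for.

Section~\ref{sec-setting} states the result and reviews existing work. Section~\ref{sec-frame} gives the method and reduces its analysis to three propositions. These are proved in Sections~\ref{sec-curv} and~\ref{sec-expose}.

\section{Problem settings and existing methods}\label{sec-setting}

\subsection{Convex optimization problem and main result}

We consider
\begin{equation}\label{problem}
f^*=\min\{f(x):x\in\Real^n,\ |x|\le1\},
\end{equation}
where $|\cdot|$ is the Euclidean norm and $f$ is convex and $1$-Lipschitz on the ball. Following \cite{WS}, a method with $M$ bits of memory has a state in $\{0,1\}^M$. It chooses each query point from the state, and updates the state from the answer of the oracle. Computation between calls is not restricted. A randomized method starts from a random state. We put $L=\lceil\log_2(2n/\varepsilon)\rceil$.

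\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. For every $n$ and every $\varepsilon\in(0,1/2)$, there is a randomized method with $n^{11/6}L^{C}$ bits of memory which, for every problem (\ref{problem}), evaluates $f$ at most $(nL)^C$ times and with probability at least $2/3$ returns a feasible $\hat x$ with $f(\hat x)-f^*\le\varepsilon$.
\end{thm}

The query points have $L^{O(1)}$ bits per coordinate, and only $L^{O(1)}$ bits of each value are used.

\subsection{Existing methods and lower bounds}

The subgradient method uses $O(nL)$ bits and $O(\varepsilon^{-2})$ calls, and the center of gravity method uses $O(n^2L^2)$ bits and $O(nL)$ calls \cite{WS}. The recursive cutting-plane method of \cite{BZJ2} divides the quadratic memory by a factor $p$, but its number of calls is exponential in $p$.

Marsden, Sharan, Sidford and Valiant \cite{MSSV} proved that nearly linear memory excludes the optimal number of calls. This was extended to all subquadratic memory and strengthened in \cite{BZJ1,CP,MNS}. These lower bounds are polynomial in $n$. Theorem~\ref{main} shows that they cannot be made superpolynomial at memory $n^{11/6}L^C$. Superpolynomial lower bounds are known for feasibility problems with a separation oracle \cite{Bl,YB}. Linear systems, on the other hand, can be solved in nearly linear space and polynomial time by modular arithmetic \cite{LNY}.

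Several ideas below are classical. The outer loop is a random-walk method in the style of \cite{BV}. Section~\ref{ssec-plant} uses a volume argument of Alexandrov type. Section~\ref{ssec-camp} combines a Campanato iteration \cite{Ca} with a form of Glaeser's inequality \cite{Gl}. Section~\ref{sec-expose} uses a Calder\'on--Zygmund stopping time and a proximal version of the rescaling of Tyler and Forster \cite{Ty,Fo}. Lemma~\ref{planes}(i) is a simple relative of the sampling theorem of Klartag and Regev \cite{KR}.

\subsection{Conventions and tools}

The letter $P$ denotes a quantity bounded by a fixed power of $L$, and may change from line to line. We assume that $n$ is large and $L\le n^{c_0}$, where $c_0$ is so small that every $P$ below is at most $n^{0.001}$. Remark~\ref{explicit} covers the remaining range.

A quantity is {\it negligible} if it can be made smaller than $n^{-c}$, for any constant $c$, by increasing sample sizes and accuracy parameters without changing the exponents fixed before. Real numbers are stored with $P$ bits. The matrices we invert have eigenvalues in $[2^{-P},2^P]$, so rounding errors are negligible. Expectations of polynomially bounded variables are computed by sampling, with negligible error.

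We let the method read a random tape as often as it likes. This costs $nP$ bits, by the argument of Newman \cite{New}. Indeed, there are at most $2^{2^{nP}}$ rounded oracles on the grid of queries. By Hoeffding's inequality, some list of $2^{nP}$ tapes has nearly the same success probability as a random tape for each of these oracles. The initial state holds a random index into this list.

We use the following facts.
\begin{itemize}
\item[(T1)] Suppose the entries of an $n\times n$ matrix have $P$ bits and can be recomputed on demand. Then its determinant can be found with $nP$ bits and polynomially many accesses. To see this, compute the traces of its powers modulo primes larger than $n$, and apply Newton's identities and the Chinese remainder theorem. Ratios of minors then give the entries of the inverse and of the Cholesky factor, and a test of positive definiteness.
\item[(T2)] A convex body lying between concentric balls of ratio $q$ can be sampled almost uniformly with $nP$ bits and ${\rm poly}(n,q)$ approximate membership tests \cite{DFK}. A body with centroid $0$ and covariance $I$ lies between the balls of radii $1$ and $n+1$ \cite{KLS}.
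\item[(T3)] An event of Gaussian probability $p$ has probability $O(\sqrt p)$ after a translation of length $O(1)$ in the norm of the inverse covariance. If $u_1,\dots,u_R$ are standard Gaussian vectors with joint Gaussian covariance at most $4I$, then $\Prob(u_i\in A_i\ \forall i)\le\prod_i\Prob(u_i\in A_i)^{1/4}$ \cite{CDP}.
\item[(T4)] The distance $d(Z,Y)=\|\log(Z^{-1/2}YZ^{-1/2})\|_F$ on positive definite matrices is invariant under congruence, and $d(Z,Y)\ge\|\log Z-\log Y\|_F$ \cite[Chapter 6]{Bh}.
\end{itemize}

\begin{lem}\label{planes}
Let $V$ be a standard Gaussian matrix with $r$ columns and at most $n$ rows, and let $\theta$ be uniform on the unit sphere of $\Real^r$.

(i) If $0\le\phi\le1$ has Gaussian mean $\bar\phi$ and $1\le a\le\sqrt r$, then
\[\E_V|\E_\theta\phi(V\theta)-\bar\phi|\le O(a^{1/2}r^{-1/4})\,\bar\phi+2e^{-a}.\]

(ii) Let $r=L^2$ and $|\phi|\le1$. There is a function $\phi^\flat$, with third derivative of norm $O(n^3)$, such that $\E_V(\E_\theta(\phi-\phi^\flat)(y+jV\theta))^2$ is negligible for every $y$ and $j=1,2,3$.
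\end{lem}

\begin{proof}
For independent $\theta,\theta'$, the vectors $V\theta$ and $V\theta'$ are standard Gaussian with correlation $t=\innprod{\theta}{\theta'}$.

(i) We may assume $\bar\phi\ge e^{-a}$. Hypercontractivity gives $\E_V\phi(V\theta)\phi(V\theta')\le\bar\phi^{2/(1+|t|)}\le\bar\phi^2e^{2a|t|}$. So the variance of $\E_\theta\phi(V\theta)$ is $O(a/\sqrt r)\bar\phi^2$.

(ii) Let $G$ be convolution with $\cN(0,n^{-2}I)$, and define $\phi-\phi^\flat=(I-G)^c\phi$ for a large constant integer $c$. Then $\phi^\flat$ is a combination of $G\phi,\dots,G^c\phi$, which gives the derivative bound. Put $D=L^2$. Moving the $c$ Laplacians in $(I-G)^c$ onto the Hermite functions shows that the part of $z\mapsto(\phi-\phi^\flat)(y+jz)$ of Hermite degree at most $D$ has norm at most $((D+2c)/n)^c$. So the second moment is at most $((D+2c)/n)^{2c}+4^c\,\E|t|^D$.
\end{proof}

\section{A framework for methods with implicit preconditioners}\label{sec-frame}

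\subsection{Records and the general method}

Let $Q$ be a level set of $f$ in the ball and let $z$ be an interior point. Let $g$ be the norm with unit ball $(Q-z)\cap(z-Q)$. Bisection evaluates $g$ to $P$ bits with $P$ calls to $f$.

\begin{defi}
A {\it record} is a string of $n^{11/6}P$ bits. A quantity is {\it readable} if it can be computed from the record and the tape with $n^{11/6}P$ bits and $n^{C_0}$ evaluations of $g$. Here $C_0$ is an absolute constant.
\end{defi}

We say that {\it good coordinates} are available if we can compute, entry by entry, a linear change of variables after which
\begin{equation}\label{good}
\{|v|\le1\}\subset Q-z\subset\{|v|\le n^2\},\qquad\text{and hence}\qquad n^{-2}|v|\le g(v)\le|v|.
\end{equation}
They may be used to construct a record, but not to read it.

\begin{thm}\label{rebuild}
Suppose that $Q$ contains a ball of radius $\varepsilon/2$ and that good coordinates are available. With $n^{11/6}P$ bits, and polynomially many evaluations of $g$ and accesses to these coordinates, one can construct a record and a matrix $N$ readable from it such that, in the good coordinates,
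\[n^{-C_1}I\preceq N\preceq n^{C_1}I.\]
The constant $C_1$ is absolute and the failure probability is negligible.
\end{thm}

\begin{algorithm}\label{outer}
Start with the unit ball $Q$, $z=0$ and $N=I$. Repeat the following $O(nL)$ times, and return the best point evaluated.
\begin{itemize}
\item[(1)] Sample $Q$ by (T2) in the coordinates given by $N$. Let $t$ be the empirical median of $f$, rounded up to a multiple of $\varepsilon/(100n)$. Put $Q'=Q\cap\{f\le t\}$.
\item[(2)] Let $z'$ be the mean of polynomially many new samples that fall in $Q'$. Use their covariance, suitably scaled, to define good coordinates for $(Q',z')$. An entry of the covariance is obtained by running the sampler again on the same tape.
\item[(3)] Apply Theorem~\ref{rebuild} to $(Q',z')$. Erase the old record and replace $(Q,z,N)$ by the new data.
\end{itemize}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{main}]
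If $t\le f^*+\varepsilon$, an $\varepsilon$-solution has been evaluated. Otherwise, dilation about a minimizer shows that $Q'$ contains a ball of radius $\varepsilon/2$, and that rounding $t$ changes the volume by a factor at most $1.1$. Thus ${\rm vol}\,Q'/{\rm vol}\,Q\in[1/4,3/4]$, apart from an event of negligible probability. This can happen only $O(nL)$ times.

By (T2), step (2) gives (\ref{good}). A record is read without reference to earlier records, so every iteration obeys the same polynomial bound on calls. At most two records are kept at a time. We stop the method if it exceeds either budget.
\end{proof}

\begin{rem}\label{explicit}
If step (3) simply stores the inverse covariance, Method~\ref{outer} minimizes a convex function of $d\le n$ variables to accuracy $2^{-P}$ with $d^2P$ bits and polynomially many approximate values. This proves Theorem~\ref{main} when $n$ is bounded or $L>n^{c_0}$. We also use it as a subroutine. After $nP$ repetitions, a single tape succeeds on all inputs specified by $nP$ bits, so the subroutine is reproducible.
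\end{rem}

\subsection{Construction of the record}

From now on we write everything in the good coordinates, and we put
\[k=\lceil n^{5/6}\rceil,\qquad K=\lceil n^{2/3}\rceil,\qquad \mu=n^{-12},\qquad\Lambda=n^{15},\qquad r_0=2^{-L^2}.\]
Vectors in the record are stored in the original coordinates. A multiple $N_0$ of the original Euclidean form satisfies $2^{-O(L)}I\preceq N_0\preceq I$. A Gaussian vector with covariance proportional to $N_0^{-1}$ is therefore readable from its position on the tape.

\begin{prop}\label{plant}
Let $E$ be a stored subspace of dimension $k$. One can construct a smooth convex $1$-Lipschitz function $h$ and a law $\cD$ with the following properties. The law $\cD$ is a uniform mixture of Gaussian laws, called {\rm clouds}, with covariance at least $2^{-O(L)}I$. Samples of $\cD$, and values of $h$ to any prescribed accuracy $2^{-P}$, are readable from $\sqrt kP$ stored vectors. Moreover:
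\begin{itemize}
\item[(a)] Call $y$ {\rm regular} if $h(y+v)-h(y)-\innprod{\nabla h(y)}v\le\Lambda|v|^2$ for all $|v|\le r_0$. All but a negligible fraction of the clouds are {\rm good}, meaning that they give probability at most $2^{-n^{1/3}}$ to irregular points.
\item[(b)] There is a subspace $E'\subset E$ of dimension at least $k/4$ such that, for $v\in E'$ with $|v|\le r_0$,
\[\Prob_{y\sim\cD}\big(h(y+v)-2h(y)+h(y-v)\ge\mu|v|^2/4\big)\ge n^{-26}.\]
\end{itemize}
\end{prop}

Translations of length $n^{O(1)}r_0$ change $\cD$ negligibly. All later displacements are of this size, apart from negligible Gaussian tails. In the next two statements, $S$ is a matrix with computable entries and $2^{-O(L)}I\preceq S\preceq nPI$.

\begin{prop}\label{expose}
Let $\psi_\omega:\Real^n\to[0,1]$ be a readable random family of smooth $2^P$-Lipschitz functions. Call $(\omega,y)$ {\rm ordinary} if $|\nabla\psi_\omega(y)|\le\gamma$ and the first-order Taylor remainder at $y$ is at most $2^P|v|^2$ in absolute value for $|v|\le r_0$. Suppose that in each good cloud the other pairs have probability at most $2^{-L^{c''}}$, where $c''$ is a sufficiently large constant.

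For every $c$ there is $c'$ such that, if $2^{-P}\le\lambda\le r_0^2$ and $\lambda\gamma\le n^{-c'}$, one can find one of the following.
\begin{itemize}
\item[(i)] A matrix $S'\preceq(1+1/L)S+I$, equal to $S$ plus $KP$ stored positive rank-one terms, such that
\[\E(\psi_\omega(y+v)-\psi_\omega(y))^2\le n^{-c},\qquad y\sim\cD,\quad v\sim\cN(0,\lambda^2S'^{-1}).\]
\item[(ii)] At most $2K$ vectors $a_i$ with $|a_i|\le1$, readable from $K^{3/4}P$ further stored vectors and $KP$ bits, such that $\log\det(S+\sum a_ia_i^T)-\log\det S\ge K/P$. Reading them uses only values of the $\psi_\omega$.
\end{itemize}
\end{prop}

\begin{prop}\label{camp}
Given $h$, $\cD$ and $S$, one can find either vectors as in Proposition~\ref{expose}(ii), whose reading uses only values of $h$, or a number $\lambda\in[2^{-P},r_0^2]$ and a matrix $S'\preceq n^2I$ with the following properties. The matrix $S'$ equals $S$ plus $KP$ stored positive rank-one terms. With probability at least $1-n^{-27}$ over $x\sim\cD$, there is a polynomial $q$ of degree at most two with
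\begin{equation}\label{quadratic}
\Prob\big(|h(y)-q(y)|>\kappa\lambda^2\big)\le n^{-100},\qquad y\sim\cN(x,\lambda^2S'^{-1}).
\end{equation}
Here $\kappa=n^{C_2}$ for an absolute constant $C_2\ge15$.
\end{prop}

All three constructions use polynomially many calls and $n^{11/6}P$ bits, and they fail with negligible probability.

\subsection{Proof of Theorem~\ref{rebuild}}

We maintain matrices $S\preceq N$, starting from $S=N=N_0$, and repeat the following.

{\it Finding a deficient subspace.} Put $\nu=n^{-14}$. Given unit vectors $w_1,\dots,w_j$, let $B=N+\sum w_iw_i^T$. If all diagonal entries of $B^{-1}$ are below $1/\nu$, then $B\succeq(\nu/n)I$. In that case we store the $w_i$ and output $B$.

Otherwise, normalizing the corresponding column of $B^{-1}$ gives a unit vector $w_{j+1}$ with $w_{j+1}^TBw_{j+1}\le\nu$. If we reach $j=k$, these vectors are nearly orthonormal, and $N\preceq2k\nu I$ on their span $E$. We apply Propositions~\ref{plant} and~\ref{camp}.

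{\it First alternative.} If we obtain vectors $a_i$, we add $\sum a_ia_i^T$ to both $S$ and $N$. This stores $(\sqrt k+K^{3/4})P\le n^{1/2}P$ vectors and raises $\log\det S$ by $K/P$.

{\it Second alternative.} Otherwise, draw $x$ and $y$ as in (\ref{quadratic}). Let $v_1,\dots,v_n$ be the Cholesky basis that is orthonormal for $S'/\lambda^2$. Define
\[v_i^T\hat Hv_j=h(y+v_i+v_j)-h(y+v_i)-h(y+v_j)+h(y),\qquad H^+=\hat H+6n\kappa S'.\]
By (T3), with probability $1-O(n^{-27})$ we have $\pm(\hat H-\nabla^2q)\preceq5n\kappa S'$.

Suppose that (\ref{quadratic}) holds and that most $y$ are regular, which is the case for all but an $O(n^{-27})$ fraction of the $x$. For each $v$ with $v^TS'v=\lambda^2$, there is then a regular point $y'$ such that $|h-q|\le\kappa\lambda^2$ at $y'$ and at $y'\pm v$. Taking second differences gives $-4\kappa S'\preceq\nabla^2q\preceq2\Lambda I+4\kappa S'$. Hence
\begin{equation}\label{Hplus}
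0\prec H^+\prec n^{C_2+4}I.
\end{equation}
For a fixed $v$ with $v^TS'v=\lambda^2$, the same comparison at $y$ gives
\[v^TH^+v\ge h(y+v)-2h(y)+h(y-v)\]
with probability $1-O(n^{-27})$.

We draw such samples repeatedly. We add $H^+$ to $N$ whenever it satisfies (\ref{Hplus}) and at least doubles $\det N$. As long as $\det N$ has grown by less than $2^{k/8}$, the form $N$ has at most doubled on a subspace of codimension less than $k/8$. So there is a nonzero $v\in E'$ with $v^TNv\le4k\nu|v|^2\le\mu|v|^2/4$. By Proposition~\ref{plant}(b), a sample is then accepted with probability at least $n^{-26}/2$.

Thus $\log\det N$ rises by $\Omega(k)$. We store $KP$ vectors and the tape positions of the accepted samples.

{\it Counting.} Each term added to $S$ or $N$ has polynomially bounded norm. Since $N_0\succeq2^{-O(L)}I$, each log-determinant can rise by only $O(nL)$. So the first alternative occurs at most $n^{1/3}P$ times and the second at most $n^{1/6}P$ times. It follows that $S\preceq nPI$, that $N\preceq n^{O(1)}I$, and that $n^{5/6}P$ vectors are stored in all.

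An entry of $S$ is read from values of the functions $h$. An entry of $H^+$ is read from such values and, by (T1), from the earlier terms of $S$. No matrix $H^+$ is needed to read another one. So the depth of these computations is bounded, and $N$ is readable. \qed

\section{Curvature and quadratic approximation}\label{sec-curv}

\subsection{Proof of Proposition~\ref{plant}}\label{ssec-plant}

{\it Regularization.} Let $\bar g$ be a Gaussian smoothing of $g$ whose uniform error is below the prescribed accuracy. Put $R=\sqrt kP$ with $P$ sufficiently large, $\sigma=\mu/(100n)$ and $\Lambda_0=4/\sigma$. Draw a standard Gaussian $n\times R$ matrix $U$, and work on the event $\|U\|\le3\sqrt n$. Define
\[h(y)=\min_{t\in\Real^R}\Big\{\bar g(y+Ut)+\frac{|t|^2}{2\sigma}\Big\},\qquad\cB=\{y:\|\nabla^2h(y)\|>\Lambda_0\}.\]
Then $0\le\bar g-h\le5n\sigma$. The function $h$ is $1$-Lipschitz, and its second and third derivatives are bounded by $2^P$. Its values are read by Remark~\ref{explicit}, with $g$ in place of $\bar g$. We claim that, for each fixed $x$,
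\begin{equation}\label{badset}
\E_U\Prob_{y\sim\cN(x,I)}(y\in\cB)\le e^{-\Omega(R)}.
\end{equation}

Write $y'=y+Ut$ at the minimum, and $H=\nabla^2\bar g(y')$. Then
\[y=y'+\sigma UU^T\nabla\bar g(y'),\qquad\nabla^2h(y)=(H^{-1}+\sigma UU^T)^{-1}.\]
The Jacobian determinant of $y'\mapsto y$ is at most $\det(I+9n\sigma H)$. We may restrict to $|y'-x|\le n$, where a displacement of length $n^{-2}$ changes the Gaussian density by a bounded factor. Since $y'\mapsto y'+n^{-2}\nabla\bar g(y')$ is injective, $\det(I+n^{-2}H)$ has Gaussian integral $O(1)$ on this region.

If $H$ has at least $R/2$ eigenvalues above $1/(9n\sigma)$, the first determinant is at most $e^{-R/2}$ times the second. Otherwise let $F$ be the span of the corresponding eigenvectors. With probability $1-e^{-\Omega(R)}$ we have $|U^Tv|\ge|v|$ on $F$. For $v=v_1+v_2\in F\oplus F^\perp$ we then get
\[v^T(H^{-1}+\sigma UU^T)v\ge9n\sigma|v_2|^2+\sigma|U^Tv|^2\ge\sigma\max\{|v_2|^2,|v_1|^2/2\}\ge\sigma|v|^2/4,\]
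so $y\notin\cB$. Integrating over $y'$ proves (\ref{badset}).

{\it Choice of the clouds.} Let $m$ be a large power of $n$. Choose unit vectors $\theta_1,\dots,\theta_m$ in dimension $O(R\log m)$ such that any $R$ of them have Gram matrix at most $4I$; random vectors have this property. Put $u_j=U'\theta_j$ for a second stored Gaussian matrix $U'$.

Let $z$ be a centered Gaussian vector whose covariance is a multiple of $N_0^{-1}$ between $2^{-O(L)}I$ and $n^{-4}I$. The $j$-th cloud at $x$ is the law of $x+u_j+z$. Draw polynomially many copies of $z$ for each $j$, and call the resulting shifts $u_j+z$ by the names $\xi_1,\dots,\xi_M$. For $c$ uniform in the ball of radius $1/(2n^2)$ in $E$, let $\bar x$ minimize
\[\frac1M\sum_lh(x+\xi_l)+\frac\mu2|x|^2-\innprod cx,\qquad x\in E.\]
By (\ref{good}), $|\bar x|\le n^3$. We compute $\bar x$ to accuracy $r_0$ by Remark~\ref{explicit}, and let $\cD$ be the mixture of the clouds at the computed point.

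{\it Few samples are bad.} Say that $U$ {\it suits} $x$ if $\Prob(x+u+z\in\cB)\le e^{-c_1R}$, where $u$ is standard Gaussian and $c_1>0$ is a small constant. By strong convexity, $\bar x$ is within distance $1$ of the minimizer obtained with $\bar g$ in place of $h$. That minimizer is independent of $U$. So (\ref{badset}) and (T3) show that $U$ suits all points within distance $1$ of $\bar x$, apart from an event of negligible probability.

Call a cloud bad if it gives $\cB$ probability above $e^{-c_1R/2}$. Fix $U$ and a point $x$ that it suits. By (T3), the probability that $R$ clouds at $x$ are bad is at most $m^Re^{-c_1R^2/8}$. The probability that $R$ samples from the other clouds lie in $\cB$ is at most $M^Re^{-c_1R^2/2}$.

Take a net of $2^{kP}$ points in $\{x\in E:|x|\le n^3\}$, so fine that Hessians change negligibly between a point and its nearest net point. By the choice of $R$, neither event occurs at any net point that $U$ suits. Consequently $\|\nabla^2h(\bar x+\xi_l)\|\le2\Lambda_0$ for all $l$ outside a set $J$ made of at most $R$ clouds and $R$ further samples. There are at most $(4mM)^R\le2^k$ such sets, and $|J|/M\le\mu n^3$.

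{\it A volume estimate.} For a fixed $J$, split the Hessian on $E$ of $M^{-1}\sum_lh(x+\xi_l)$ as $H_J(x)+A_J(x)$, where $H_J$ collects the terms in $J$. Suppose that $\|A_J\|\le2\Lambda_0$ and that $A_J$ has fewer than $k/4$ eigenvalues above $\mu$. Then
\[\det(\mu I+H_J+A_J)\le2^k(2\Lambda_0/\mu)^{k/4}\det(\mu I+H_J).\]
The last determinant is the Jacobian of an injective gradient map, which sends $\{|x|\le n^3\}$ into the ball of radius $2\mu n^3$. The left side is the Jacobian of $\bar x\mapsto c$. So the probability over $c$ that this situation occurs at $\bar x$ for some $J$ is at most
\[\big(16\,n^5\mu\,(2\Lambda_0/\mu)^{1/4}\big)^k\le2^{-k}.\]

{\it Conclusion.} Apply Hoeffding's inequality to the truncated Hessians $\nabla^2h\cdot1_{\cB^c}$, uniformly over the net. It shows that their mean under $\cD$ is at least $(\mu/2)I$ on a subspace $E'\subset E$ of dimension at least $k/4$. A second difference dominates the corresponding weighted average of truncated Hessians along its segment. For $v\in E'$, this average lies in $[0,\Lambda_0|v|^2]$ and has mean at least $0.49\mu|v|^2$. This gives (b).

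For (a), take a cloud that is not bad at the net point nearest to $\bar x$. Consider the segments from $y$ in the $2n$ coordinate directions with dyadic lengths between $2^{-P}$ and $2\sqrt nr_0$. By (T3) and Markov's inequality, the average of $\|\nabla^2h\|$ on each of them is at most $2\Lambda_0$, except with probability $2^Pe^{-\Omega(R)}$. Shorter segments are covered by continuity of the Hessian. The Taylor remainder is convex in $v$, and $v$ lies in a cross-polytope of dyadic radius at most $2\sqrt n|v|$. So the remainder is $O(n\Lambda_0)|v|^2\le\Lambda|v|^2$. \qed

\subsection{Proof of Proposition~\ref{camp}}\label{ssec-camp}

We use Proposition~\ref{expose}, whose proof is independent of this one. Put
\[\lambda_i=r_0^2n^{-8i},\qquad\tau_i=\tau_0(2n^{16})^{-i},\qquad\tau_0=2^{O(L)}\lambda_0^2,\qquad S_0=S.\]
We construct increasing matrices $S_i$ satisfying the following relation.
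\begin{itemize}
\item[$(R_i)$] With probability at least $1-(i+1)n^{-30}$ over $x\sim\cD$, there is a quadratic $q$ such that $|h-q|\le\tau_i$ outside a set of $\cN(x,\lambda_i^2S_i^{-1})$-measure $n^{-100}$.
\end{itemize}
The relation $(R_0)$ follows from Proposition~\ref{plant}(a). We stop when $\tau_i\le\kappa\lambda_i^2$, which takes $O(L)$ steps. Assume $(R_i)$ with $\tau=\tau_i>\kappa\lambda_i^2$.

{\it The test functions.} Draw $V$ as in Lemma~\ref{planes}(ii), and store the columns of $S_i^{-1/2}V$. Put $u=n^{-1}\lambda_iS_i^{-1/2}V\theta$ and
\[T_\theta(y)=h(y)-3h(y+u)+3h(y+2u)-h(y+3u).\]
Also store standard Gaussian vectors $w_1,\dots,w_r$, where $r$ is a large power of $L$. With $A_0=n^{60}$, let
\[\Xi_0(y)=\frac{T_\theta(y)}{8\tau},\qquad\Xi_j(y)=\frac{T_\theta(y+\sqrt\tau w_j)-T_\theta(y)}{2A_0\tau}\quad(1\le j\le r).\]
Let $\chi$ be a smooth product cutoff, equal to $1$ on $[-1,1]^{r+1}$ and supported in $[-2,2]^{r+1}$. Our family consists of $\chi(\Xi)$ and $\chi(\Xi)(2+\Xi_0)/4$, chosen with equal probability, with $\theta$ uniform.

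Suppose all the points involved are regular. On the support of $\chi(\Xi)$ we have $|\innprod{\nabla T_\theta(y)}{w_j}|\le5A_0\sqrt\tau$ for all $j$. For fixed $(\theta,y)$, the largest of these inner products is at least $|\nabla T_\theta(y)|$, except with probability $0.7^r$ over the $w_j$. Convexity and regularity give $|\nabla h(y+v)-\nabla h(y)|\le4\Lambda|v|$ for $|v|\le r_0/2$, which controls the other gradients.

So the hypotheses of Proposition~\ref{expose} hold with $\gamma=n^{61}/\sqrt\tau$. We apply it to $S_i$ with $c=200$ and $\lambda=\lambda_{i+1}$, which is allowed if $C_2$ is large. In case (ii) we are done, since the gain in log-determinant only increases when $S_i$ is replaced by $S\preceq S_i$. Otherwise put $S_{i+1}=S'$.

{\it The cutoff is usually inactive.} Fix $\theta$ and $j$. Let $\Omega$ be the set of $y$ whose four points $y,\dots,y+3u$ are regular and which satisfy
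\[|T_\theta(y)|\le8\tau,\qquad|\innprod{\nabla T_\theta(y)}{w_j}|>A_0\sqrt\tau.\]
For $y\in\Omega$ and $32/A_0<|t|\le1$, regularity gives $|T_\theta(y+t\sqrt\tau w_j)|>8\tau$. So $\Omega$ occupies at most a fraction $64/A_0$ of any segment $[y,y+\sqrt\tau w_j]$. By approximate translation invariance, $\cD(\Omega)=O(1/A_0)$. Hence the event that $|\Xi_0|\le1$ but $\chi(\Xi)\ne1$ has probability $O(r/A_0)$.

{\it Validity of $(R_{i+1})$.} Fix $x$ and $q$ as in $(R_i)$. Let $B=\{|h-q|>\tau\}$ and $\phi=(h-q)1_{B^c}$. Draw
\[x'\sim\cN(x,\lambda_i^2S_i^{-1}),\qquad y\sim\cN(x',\lambda_{i+1}^2S_{i+1}^{-1}).\]
When $x\sim\cD$, the law of $x'$ differs negligibly from $\cD$. Call $\theta$ {\it usable} for $(x',y)$ if
\begin{itemize}
\item[(1)] $\chi(\Xi(x'))=1$;
\item[(2)] each of the two test functions differs by at most $n^{-18}$ between $x'$ and $y$;
\item[(3)] $y+ju\notin B$ for $j=1,2,3$.
\end{itemize}
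Third differences annihilate $q$. So for usable $\theta$,
\begin{equation}\label{usable}
h(y)-q(y)=T_\theta(x')+3\phi(y+u)-3\phi(y+2u)+\phi(y+3u)+O(n^{-18}\tau).
\end{equation}

The following statements hold for all $x'$ outside a set of probability $n^{-31}$, and then for all $y$ outside a set of probability $n^{-100}$.

In the coordinates where $u=V\theta$, we have $|y-x'|\le2n^{-6.5}$. Lemma~\ref{planes}(ii) and Taylor's formula show that $\E_\theta\phi(y+ju)/\tau$ and $\Prob_\theta(y+ju\in B)$ are within $O(n^{-16.5})$ of quadratic polynomials in $y$. Here $\phi$ and $B$ do not depend on $V$. The law of $y$ does, but (T3) bounds it in terms of the law of $x'$, which does not.

By (T3), conditions (1) and (3) fail with overall probability $O(n^{-50})$. So (1) fails for at most a fraction $n^{-17}$ of the $\theta$, and $\Prob_\theta(y+ju\in B)$ has mean at most $n^{-17}$ given $x'$. The quadratic approximating this probability is therefore $O(n^{-16.5})$ for most $y$. The moment and tail bounds for Gaussian quadratic polynomials then give $\Prob_\theta(y+ju\in B)=O(n^{-16.5}\log n)$. Finally, by Proposition~\ref{expose}(i) with $c=200$ and Markov's inequality, (2) fails for at most a fraction $n^{-17}$ of the $\theta$.

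Now average (\ref{usable}) over the usable $\theta$. Truncate $T_\theta(x')$ to $[-16\tau,16\tau]$, which does not affect them. All terms on the right are then $O(\tau)$, so extending the average to all $\theta$ costs $O(n^{-16.5}\tau\log n)$. Thus $h(y)$ is within $O(n^{-16.5}\tau\log n)\le\tau_{i+1}$ of a quadratic polynomial in $y$. \qed

\section{Gradients with a short joint description}\label{sec-expose}

This section proves Proposition~\ref{expose}. We write $\psi$ for $\psi_\omega$.

\subsection{Reduction to dimension $K$}

For a covariance $\Sigma$, put
\[C(\Sigma)=\E[bb^T],\quad b=\nabla(\psi*\cN(0,\Sigma))(y),\qquad \Delta(\Sigma)=\E(\psi(y+v)-\psi(y))^2,\quad v\sim\cN(0,2\Sigma).\]
Apply Plancherel's theorem to $\psi$ times the square root of the density of $\cD$. Up to errors that are negligible in the coordinates where $\Sigma=I$, it gives
\[C(\Sigma)=\int\xi\xi^Te^{-\xi^T\Sigma\xi}\,d\varsigma(\xi),\qquad\Delta(\Sigma)=2\int(1-e^{-\xi^T\Sigma\xi})\,d\varsigma(\xi)\]
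for a positive measure $\varsigma$. So $C$ is decreasing, $\Delta$ is increasing, and $\Delta(4\Sigma)\le\Delta(\Sigma)+6\tr(\Sigma C(\Sigma))$.

Start with $S'=S$ and let $\Sigma=t^2S'^{-1}$. The scale $t$ doubles from $2^{-P}\lambda$, where $\Delta$ is negligible, up to $\lambda$. Put $\alpha=n^{-c-2}$. At each scale, repeat the following while $\tr(\Sigma C)>n\alpha$. Take a vector $v$ from a $\Sigma^{-1}$-orthonormal basis with $v^TCv\ge\alpha$. Put $a=Cv/(v^TCv)$ and add $aa^T$ to $\Sigma^{-1}$, that is, add $t^2aa^T$ to $S'$.

Since $\innprod av=1$, each addition doubles $\det\Sigma^{-1}$. Also $aa^T\preceq C/\alpha$, and this remains true while $\Sigma$ decreases. Moreover, $C$ is at most $2\gamma^2I$ plus a negligible multiple of $\Sigma^{-1}$. So $S'\preceq(1+1/L)S+I$ throughout, if $c'$ is large. If no scale needs $KL^2$ additions, we obtain alternative (i).

Otherwise we stop after $KL^2$ additions at one scale. Their sum has rank at most $KL^2$, and its eigenvalues relative to the initial $\Sigma^{-1}$ of that scale are at most $2^{O(L)}$. The growth of the determinant forces $K$ of these eigenvalues to exceed $1/2$. On the span $F$ of the corresponding eigenvectors we have $\Sigma^{-1}\preceq4KL^2C/\alpha$.

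Identify $F$ with $\Real^K$ by a $\Sigma^{-1}$-orthonormal basis. Until Section~\ref{ssec-names}, gradients and displacements are taken in $F$. Smoothing along $F$ only increases $C$, and $|b|\le1$. Hence
\begin{equation}\label{start}
\E[bb^T]\succeq n^{-c-4}I\quad\text{for }b=\nabla(\psi*\cN(0,I_K))(y),\qquad S|_F\preceq\lambda^2I.
\end{equation}

\subsection{Key strategy of the proof}

By (\ref{start}), the smoothed gradients are spread over $F$. The true gradients that produce them may sit on very thin sets, hidden among steeper gradients that all point in the same direction. We move independent samples towards steeper and steeper places, and use a potential to keep their directions spread. Only $K^{3/4}P$ covariances will be used for these moves.

For $b\ne0$ and $H,Y\succ0$, write
\[\ell(b,H;Y)=u^T\log(H^{-1/2}YH^{-1/2})\,u,\qquad u=H^{-1/2}b/|H^{-1/2}b|.\]

\begin{lem}\label{prox}
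Let $Z\succ0$, let $w,\delta>0$, and let $\Gamma\succeq0$ be a bounded random matrix. Let $H$ minimize $\frac12d^2(Z,H)+w\E\log(1+\delta^{-2}\tr\Gamma H^{-1})$, and put
\[X=w\,\E\frac{H^{-1/2}\Gamma H^{-1/2}}{\delta^2+\tr\Gamma H^{-1}}.\]
Then $H^{-1/2}ZH^{-1/2}=e^{-X}$ and $Z\preceq H\preceq Z+w\delta^{-2}\E\Gamma$. Moreover, for every $Y\succ0$,
\begin{equation}\label{three}
2\tr\big(X\log(H^{-1/2}YH^{-1/2})\big)\le d^2(Z,Y)-d^2(H,Y).
\end{equation}
\end{lem}

\begin{proof}
Take coordinates in which $H=I$. The first identity is the optimality condition, and the bounds follow from $0\preceq I-e^{-X}\preceq X$. By (T4), $d^2(Z,Y)\ge\|X+\log Y\|_F^2$, which gives (\ref{three}).
\end{proof}

The objective in Lemma~\ref{prox} is geodesically strongly convex. In our applications it is also polynomially smooth, so gradient descent with sampled gradients finds $H$ with negligible error.

Fix a sufficiently large power $A\ge K^4$ of $n$, depending on $c$. Put
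\[s_0=e^{-10},\qquad\Theta=A^5/s_0,\qquad p=A^{-21},\qquad\cY=\{Y:I\preceq Y\preceq2^PI\}.\]
We make at most $n$ updates of the kind in Lemma~\ref{prox}, each adding at most $2^PI$. We choose $\cY$ large enough to contain all the resulting matrices.

\begin{defi}
Each sample $(\omega,y)$ carries a {\it pointer} in $y+F$, of one of two kinds.
\begin{itemize}
\item A {\it final} pointer is a point together with its gradient $a$, or is {\it void}, in which case $a=0$. Its score is
\[\score(Y)=\tfrac12\log(1+\Theta^2a^TY^{-1}a).\]
\item An {\it active} pointer is a Gaussian law $\cN(x,\rho^2J^{-1}/2)$, called its {\it cell}. For the analysis it also carries a level $s$, a function $\phi=\phi_0(\psi/(\rho s))\in[0,P]$ with $\phi_0$ $1$-Lipschitz, the mean $b$ of $\rho\nabla\phi$ over the cell, and a matrix $H\in\cY$. We require $J\preceq AH$ and $b^TH^{-1}b\ge A^{-2}$. Its score is
\[\score(Y)=\log(s/s_0)-\tfrac12\ell(b,H;Y).\]
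\end{itemize}
\end{defi}

To start, apply Lemma~\ref{prox} with $Z=I$, $\Gamma=bb^T$ from (\ref{start}), $\delta=1$ and $w=w_0:=n^{c+6}$. Accept a sample with probability $b^TH^{-1}b/(1+b^TH^{-1}b)$. The total acceptance probability is $\tr X/w_0$.

We have $\tr X\ge K$. Otherwise some unit vector $v$ has $v^THv\le e$, and then $\E\innprod bv^2\le8K/w_0$, contrary to (\ref{start}). Also $\|X\|\le\log(1+w_0)$. So, given acceptance, $\E uu^T\preceq I/K'$, where $K'=K/\log(1+w_0)$.

From now on we condition on acceptance. We give each sample the active pointer with cell $\cN(y,I)$, $\rho=s=1$ and $\phi=\psi$. In the negligible event $b^TH^{-1}b<A^{-2}$ we make it void. Since $H\succeq I$, we have $\E\ell(b,H;Y)\le\log\det Y/K'$ for $Y\succeq I$. Thus the potential
\[\Phi=\min_{Y\in\cY}\Big\{\E\score(Y)+\frac{\log\det Y}{2K'}\Big\}\]
is initially at least $9$.

Each pointer will move at most $P$ times, each time by rejection sampling with polynomially many trials. So its position has density at most $2^P$ with respect to its cloud, outside a negligible event. Hence all but a negligible fraction of the cells give negligible mass to points that are not ordinary. We disregard the other cells, which changes the expectations below negligibly.

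\subsection{Measuring the variation in a cell}

Let $\eta(t)=\log(1+t^2)$ and $\zeta(t)=L^{-2}\log(1+e^{L^2(t-1)})$. For $t\ge0$ we have
\[\zeta'\le L^2\zeta,\qquad\zeta\le(1+t)\zeta',\]
and $\zeta$ is negligible on $[0,1/2]$. Take $\rho_0=2^{-P}$ so small that, at ordinary points, difference quotients at scale $n^{O(1)}\rho_0$ differ negligibly from derivatives.

Given an active pointer, a new level $s\ge s_0$, and a new matrix $J\succeq I/K$, draw $y$ from the cell and put
\[\phi_{y,\rho}(v)=\eta\Big(\frac{\psi(y+\rho v)-\psi(y)}{\rho s}\Big)\quad(\rho_0\le\rho\le1/s_0),\qquad\phi_{y,0}(v)=\eta\Big(\frac{A^4\innprod{\nabla\psi(y)}v}s\Big).\]
Let $\bar\phi_{y,\rho}$ be the mean over $v\sim\cN(0,J^{-1})$. The {\it activity} of the pointer is
\[\mathcal A(J,s)=\E_y\int\zeta(\bar\phi_{y,\rho})\,d\pi(\rho),\]
where $\pi$ is $d\rho/\rho$ on $[\rho_0,1/s_0]$ plus an atom of sufficiently large mass $P$ at $0$.

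The next lemma says that a cell contains a place steeper than its score indicates, or else a large true gradient.

\begin{lem}\label{steeper}
Let $Y\in\cY$. The score of an active pointer at $Y$ is at most $P$. If $J\preceq AY$ and $0\le\log(s/s_0)\le\score(Y)+3$, then $\mathcal A(J,s)\ge4p$.
\end{lem}

\begin{proof}
Denote the data of the pointer by $\rho_1,s_1,\phi,b,H$, and put $\ell=\ell(b,H;Y)$. The spectrum of $\log(H^{-1/2}YH^{-1/2})$ lies in $[-P,P]$. So at least $1/P$ of the spectral mass of $u$ lies below $\ell+1$. Projecting onto this part gives a vector $v$ with
\[v^THv=1,\qquad v^TYv\le e^{\ell+1},\qquad\innprod bv\ge1/(AP).\]
Put $\mathbf d=\rho_1A^{-3}v$. Its squared length in the norm of the inverse covariance of the cell is at most $2A^{-5}$. Hence
\[\E[\phi(y+\mathbf d)-\phi(y)]\ge A^{-4}/P-PA^{-5}.\]
It follows that $|\psi(y+\mathbf d)-\psi(y)|\ge\rho_1s_1A^{-5}$ with probability at least $A^{-5}$.

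Define the slope of a segment as the absolute increment of $\psi$ divided by the $Y$-length. The segments just found have slope at least $s_0e^{\score(Y)}A^{-2}/2$. Since $\psi$ is $2^P$-Lipschitz and $Y\succeq I$, this bounds the score. Under the hypothesis on $s$, their slope is at least $sA^{-3}$.

Bisect such a segment repeatedly. Call an interval {\it short} if its $Y$-length is at most $2\rho_0$, and {\it steep} if its $Y$-length is at least $\rho_0$ and its slope exceeds $100\sqrt As$. Stop at intervals that are short or have a steep half. Unless the whole segment is itself steep or short, all stopped intervals have slope at most $100\sqrt As$, and their increments add up to that of the segment. So a fraction $\Omega(A^{-3.5})$ of the segment is covered either by steep intervals or by short intervals of slope at least $sA^{-3}/4$.

There are $P$ levels of bisection. By averaging, some fixed dyadic part of $[y,y+\mathbf d]$ is of one fixed kind with probability at least $A^{-10}$.

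Consider a steep interval of $Y$-length $t$, and let $\rho\in[\sqrt At,2\sqrt At]$. This lies in $[\rho_0,1/s_0]$ because $0\le\psi\le1$. The Gaussian laws with covariance $\rho^2J^{-1}$ centered at its two endpoints have overlap at least $1/2$. The values of $\psi$ at the endpoints differ by at least $50\rho s$. So at one endpoint $\bar\phi\ge\eta(25)/4>3/2$.

At an ordinary endpoint of a short interval of the second kind, we have $\nabla\psi^TJ^{-1}\nabla\psi\ge s^2A^{-7}/25$. So again $\bar\phi>3/2$, now with $\rho=0$.

The endpoints are translates of $y$ to which (T3) applies. Therefore $\mathcal A=\Omega(A^{-20})\ge4p$.
\end{proof}

Write $v=v_1+v_2$ with $v_1,v_2$ independent and of law $\cN(0,J^{-1}/2)$. Put
\[b=b(y,\rho,v_1)=\E_{v_2}\nabla\phi_{y,\rho}(v_1+v_2),\qquad\Gamma=\frac1{p+\mathcal A}\,\E_y\int\zeta'(\bar\phi_{y,\rho})\,\E_{v_1}[bb^T]\,d\pi(\rho).\]

\begin{lem}\label{deriv}
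In coordinates where $J=I$, let $M$ be the derivative of $\log(p+\mathcal A)$ with respect to the covariance $J^{-1}$. Then $\|M\|_F\le P$ and $\tr\Gamma\le P$. For every orthogonal projection $\Pi$,
\begin{equation}\label{MGamma}
(\tr\Pi M)^2\le P\cdot{\rm rank}\,\Pi\cdot\tr\Pi\Gamma.
\end{equation}
Moreover, $\tr M\ge\mathcal A/(P(p+\mathcal A))$, up to a negligible error.
\end{lem}

\begin{proof}
The derivative of $\bar\phi$ is $\frac12\E[\phi(v)(vv^T-I)]=\E[bv_1^T]$, and $\E\phi^2\le P$. The weights $\zeta'/(p+\mathcal A)$ have total mass at most $L^2$. The first three bounds now follow from the inequalities of Bessel and Cauchy--Schwarz.

For the trace, replace $v$ by $tv$, substitute $\rho'=t\rho$, and differentiate at $t=1$. Let $x$ denote the argument of $\eta$. Each $\rho$ contributes $\zeta'(\bar\phi)\E[x\eta'(x)]$. This is at least $\zeta'(\bar\phi)\bar\phi/P$, because $x\eta'(x)\ge\eta(x)/(1+\eta(x))$ and $\eta(x)\le P$ outside a negligible tail. So it is at least $\zeta(\bar\phi)/P$, up to a negligible error.

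The only negative boundary term is $-\zeta(\bar\phi_{y,\rho_0})$. At ordinary points, $\bar\phi_{y,\rho_0}\le\bar\phi_{y,0}$ up to a negligible error. So half of the contribution of the atom absorbs this term.
\end{proof}

\subsection{Increasing the potential}

Let $P_1$ be a power of $L$ that dominates all the quantities $P$ introduced so far in this section. Put $\iota=P_1^{-4}$ and $w=\iota K'$. A {\it phase} consists of $P$ {\it runs}. Every run starts from the same law of pointers, but the matrix $Z$ is passed from one run to the next. The first run starts with $Z=I$.

\begin{algorithm}[One run]\label{run}\ 
\begin{itemize}
\item[(0)] Apply Lemma~\ref{prox} with $\delta=1$, taking $\Gamma=\Theta^2aa^T$ for final pointers and $\Gamma=0$ for the others. Replace $Z$ by $H$. Declare all active pointers {\it waiting}, with new level $s=s_0e^{P_1+2}$.
\item[(1)] While the probability of waiting exceeds $\iota$, do the following.
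\begin{itemize}
\item[(a)] By gradient descent from $J=Z$, find a stationary point $J$ of
\[\log\det J+\tr ZJ^{-1}+K^{0.3}\,\E\big[1_{\rm waiting}\log(p+\mathcal A(J,s))\big].\]
\item[(b)] Apply Lemma~\ref{prox} to $1_{\rm waiting}\Gamma$, with $\delta=1/K$. If this gives $\tr X>K^{0.61}$, choose instead $\delta\in[1/K,K]$ with $\tr X=K^{0.61}$.
\item[(c)] Replace each waiting pointer with probability $\tr\Gamma H^{-1}/(\delta^2+\tr\Gamma H^{-1})$. To do so, draw $(y,\rho,v_1)$ from its law reweighted by $\zeta'(\bar\phi_{y,\rho})\,b^TH^{-1}b$. If $b^TH^{-1}b<A^{-2}$, the new pointer is void. Otherwise it is the final pointer at $y$ when $\rho=0$, and the active pointer with cell $\cN(y+\rho v_1,\rho^2J^{-1}/2)$ and data $s,b,H$ when $\rho>0$. New pointers do not wait.
\item[(d)] For each pointer still waiting with $\mathcal A(J,s)\le2p$, divide $s$ by $e$, and make the pointer void if $s<s_0$. Replace $Z$ by $H$.
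\end{itemize}
\item[(2)] Make the remaining waiting pointers void. Call the current matrix $Z_e$. Pass to the next run the matrix $Z_+$ obtained from $e^{-\iota}Z_e$ by raising all eigenvalues below $1$ to $1$.
\end{itemize}
\end{algorithm}

At the end of the phase, each sample uses the outcome of one uniformly chosen run.

\begin{lem}\label{step}
Step (b) is well defined and gives $J\preceq AH$. A run makes at most $K^{3/4}P$ iterations of (1).
\end{lem}

\begin{proof}
Take coordinates in which $J=I$, and let $\bar M=\E[1_{\rm waiting}M]$. Stationarity reads
\begin{equation}\label{stat}
K^{0.3}\bar M=I-Z.
\end{equation}
Since $J$ was reached by descent from $Z$, we have $\tr Z-\log\det Z-K\le K^{0.3}P$. Thus $Z\preceq K^{0.3}PI$; in particular the condition $J\succeq I/K$ holds in the original coordinates of $F$.

Let $Z'$ be obtained from $Z$ by raising the eigenvalues below $1$ to $1$. Then $d^2(Z,Z')\le K^{0.6}P$. Now $\tr X$ is at most the optimal value in Lemma~\ref{prox}. Testing with $Z'$ shows that $\tr X\le K^{0.6}P$ when $\delta=K$. So $\delta$ can be found by continuity and bisection.

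Call a waiting pointer {\it heavy} if $\tr\Gamma H^{-1}>\delta^2$. Heavy pointers have probability at most $2\tr X/w\le K^{-0.39}P$.

Let $v$ be a unit vector. If $v^TZv\ge1/2$, then $v^THv\ge1/2$. Otherwise (\ref{stat}) gives $v^T\bar Mv\ge K^{-0.3}/2$. Heavy pointers contribute at most half of this. The others have $v^T\Gamma v\le\delta^2v^THv$, so (\ref{MGamma}) yields $v^THv\ge K^{-2.6}/P\ge1/A$. This proves $J\preceq AH$.

If $\tr X\ge K^{1/4}$, step (c) removes waiting probability $\tr X/w\ge K^{-3/4}$. This can happen at most $K^{3/4}$ times.

Suppose that $\tr X<K^{1/4}$, so that $\delta=1/K$. Then $H\preceq eZ\preceq K^{0.3}PI$ on a subspace of codimension at most $K^{1/4}$. Let $\Pi$ be the projection onto it. We bound $\tr\bar M$ in three parts.
\begin{itemize}
\item Heavy pointers have probability at most $K^{-3/4}P$, so they contribute at most $K^{-1/4}P$ to $\tr\Pi\bar M$.
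\item The others have $\tr\Pi\Gamma\le K^{-1.7}P$, so by (\ref{MGamma}) they contribute at most $K^{-0.35}P$.
\item By (\ref{stat}), $\tr(I-\Pi)\bar M\le K^{-0.05}$.
\end{itemize}
Hence $\tr\bar M\le2K^{-0.05}$. By the last assertion of Lemma~\ref{deriv}, waiting pointers with $\mathcal A\ge p$ have probability less than $\iota/2$. So pointers of total probability at least $\iota/2$ are replaced or have their level lowered. A level can be lowered only $P$ times, so this case occurs at most $P$ times.
\end{proof}

\begin{lem}\label{phase}
If the probability of being active is at least $1/P_1$, a phase increases $\Phi$ by at least $1/P_1$.
\end{lem}

\begin{proof}
Fix $Y\in\cY$ and a run, with initial matrix $Z_b$. The matrices $Z$ increase during the run, so every $J$ satisfies $J\preceq AZ_e$. By Lemma~\ref{steeper}, a level is lowered only when $\log(s/s_0)>\score(Z_e)+3$. So at all times
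\begin{equation}\label{level}
\log(s/s_0)\ge\score(Z_e)+2,
\end{equation}
where the score is that of the old pointer. In particular, a pointer made void in (d) has new score $0\ge\score(Z_e)+2$.

A pointer created in (c) that is not void has new score at least $\log(s/s_0)-\frac12\ell(b,H;Y)$. For $\rho>0$ this is the definition. For $\rho=0$, the vector $b$ is a multiple of $a$ with factor at most $A^4/s$ in absolute value. Hence $\Theta^2a^TH^{-1}a\ge(s/s_0)^2$, and the bound follows from concavity of the logarithm. The void outcome in (c) has probability at most $PK^2A^{-2}$ per iteration.

By construction, $\E[1_{\rm replaced}\,uu^T]=X/w$. So (\ref{three}) gives
\[\tfrac12\E[1_{\rm replaced}\,\ell(b,H;Y)]\le\frac{d^2(Z,Y)-d^2(H,Y)}{4w}.\]
For the old final pointers, concavity of the logarithm and (\ref{three}) give the same bound for $\E[1_{\rm final}(\score(H)-\score(Y))]$ in step (0). Also $\score(H)\ge\score(Z_e)$ for them. Step (2) loses at most $O(\iota P_1)$.

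Sum these bounds and use (\ref{level}). Writing $\score'$ for the new score, we get
\begin{equation}\label{runbound}
\E\score'(Y)\ge\E\score(Z_e)+\frac2{P_1}-O(\iota P_1)-\frac{d^2(Z_b,Y)-d^2(Z_e,Y)}{4w}.
\end{equation}

Raising eigenvalues to $1$ does not increase the distance to $Y\succeq I$. To see this, put $X=\log Z_+-\log(e^{-\iota}Z_e)\succeq0$, so that $X\log Z_+=0$. Operator monotonicity gives $\log(Z_+^{-1/2}YZ_+^{-1/2})\succeq-\log Z_+$, and the claim follows from (T4) as in Lemma~\ref{prox}. Therefore
\[d^2(Z_+,Y)\le d^2(Z_e,Y)-2\iota(\log\det Z_e-\log\det Y)+K\iota^2.\]
Insert this in (\ref{runbound}), and use $w=\iota K'$ and $Z_e\in\cY$:
\[\E\score'(Y)+\frac{\log\det Y}{2K'}\ge\Phi+\frac2{P_1}-O(\iota P_1)-\frac{d^2(Z_b,Y)-d^2(Z_+,Y)}{4w}.\]
The last term telescopes over the runs, and $d^2(I,Y)/w\le P$. Averaging over sufficiently many runs, $P$ in number, proves the lemma.
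\end{proof}

Since $\Phi\le P_1$, after at most $P_1^2$ phases the probability of being active is below $1/P_1$, while still $\Phi\ge9$. All scores are at most $P_1$. Hence
\begin{equation}\label{spread}
\Prob\big(\text{the pointer is final and }\Theta^2a^TY^{-1}a\ge1\big)\ge\frac6{P_1}\quad\text{for all }Y\in\cY\text{ with }\log\det Y\le K'.
\end{equation}

\begin{rem}[Implementation]
We keep the matrices $J,H$ and the number $\delta$ of every iteration. This takes $K^{11/4}P=n^{11/6}P$ bits. An independent pointer is generated by replaying these rules on a new sample, one phase after another, at polynomial cost.

The objective in (a) is bounded below. On its initial sublevel set it is polynomially smooth in the coordinates $J=I$, since it is built from Gaussian expectations and $p\ge n^{-O(1)}$. So (\ref{stat}) is reached with negligible error in polynomially many steps.

In (b) we add a negligible multiple of $J$ to $\Gamma$, so that sampling estimates $\Gamma$ with negligible relative error. Since the resulting $H$ satisfies $J\preceq AH$, this addition has negligible effect. The proofs allow the threshold in (d) to vary between $p$ and $3p$, and they allow negligible errors in all identities. True gradients are needed only at ordinary points, where finite differences give them.
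\end{rem}

\subsection{Proof of Proposition~\ref{expose}}\label{ssec-names}

It remains to give final pointers short descriptions. A move adds to the position at most two independent Gaussian vectors: one to reach $y$ in the old cell, and $\rho v_1$. Up to scalars, their covariances are among the $K^{3/4}P$ matrices $J^{-1}$.

After all the rules have been fixed, draw an independent Gaussian $K\times r$ matrix $V$ for each phase, each $J$, and each of these two roles. Here $r$ is a large power of $L$. Store the columns of $J^{-1/2}V$ as vectors of $\Real^n$. Now propose moves using $J^{-1/2}V\theta$ in place of a vector of law $\cN(0,J^{-1})$. All tests and acceptance weights are still computed with unrestricted Gaussian samples.

We claim that this changes the law of the last pointer by at most $1/P_1$ in total variation, in expectation over the matrices $V$. The phases use independent matrices, so it suffices to change one phase, starting from the original law, and to add the errors.

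Condition on $\omega$ and the cloud, and fix the labels of the move: the indices of the two matrices $J$, the level, and the rounded scales. There are at most $2^P$ labels. Outside a negligible event, the acceptance rate is at least $n^{-O(1)}$. Also, the new position and the Gaussian vectors have joint density at most $2^P$ with respect to the product of the cloud and the Gaussian laws.

Apply Lemma~\ref{planes}(i) to each Gaussian vector in turn. With the old position fixed, it shows that the acceptance rate changes by a relative error $Pr^{-1/4}$ on average. With the new position fixed, and the original acceptance rate kept as the normalization, it shows that the density of the new position changes by $Pr^{-1/4}$ in $L^1$. The additive terms $e^{-a}$, multiplied by the density bound and the number of labels, are negligible when $a$ is a large power of $L$. Choosing $r$ large proves the claim.

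So, with probability at least $2/3$ over the matrices $V$, the bound (\ref{spread}) holds for the modified sampler with $3/P_1$ in place of $6/P_1$, for all $Y$ at once.

Start from $Y=I$ and draw pointers from the modified sampler. At each final pointer, compute the full gradient $\tilde a\in\Real^n$ by finite differences in the original coordinates, and let $a$ be its restriction to $F$. Keep it if $|\tilde a|\le2\gamma$ and $\Theta^2a^TY^{-1}a\ge1$, and then add $\Theta^2aa^T$ to $Y$. Each kept vector doubles $\det Y$. So after at most $2K$ kept vectors and polynomially many trials, we have $\log\det Y>K'$. If the trials run out, we redraw the matrices $V$.

Put $a_i=\tilde a_i/(2\gamma)$. Restricting to $F$ can only decrease the gain in log-determinant, and $S|_F\preceq\lambda^2I$. If $c'$ is so large that $2\gamma\lambda\Theta\le1$, we obtain
\[\log\det\Big(S+\sum_ia_ia_i^T\Big)-\log\det S\ge\log\det Y>K'.\]

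Each kept point is described by the tape position of its initial sample, together with the labels and the vectors $\theta$ of its $P$ moves. This takes $P$ bits. The only stored vectors needed are the $K^{3/4}P$ columns above, so the basis of $F$ and the rules are erased. This is alternative (ii). \qed

\section{Conclusion}

We have shown that general convex minimization admits polynomial oracle complexity with memory $n^{11/6}\log^{O(1)}(n/\varepsilon)$. The geometry of a level set need not be stored, because the oracle can reproduce it from a much shorter record.

Several questions remain. The exponent $11/6$ comes from balancing the two alternatives in the proof of Theorem~\ref{rebuild}, and we do not know whether nearly linear memory is compatible with polynomially many calls. Our method uses randomness throughout, and we do not know whether a deterministic method can match it. Finally, the degree of our polynomial is far above the known lower bounds, so the exact trade-off between memory and oracle calls is still open.

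\end{document}
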